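# Stochastic quantization beyond the subcritical range: scaling limit and dynamic exponent of critical φ⁴

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the lattice dynamical $\varphi^4$ equation at its critical point, with fixed coupling constant, in the dimensions where the theories of singular SPDEs do not apply. For $d\ge5$ and coupling below an explicit threshold, the stationary solution converges under diffusive scaling to a stochastic heat equation with renormalized coefficients. In the same regime we determine the relaxation time near the critical point up to constants, which proves that the dynamic critical exponent is $z=2$. For every $d\ge4$ and every coupling, all diffusive scaling limits of the critical stationary solution are Gaussian in space and time.

## 1. Introduction

### 1.1 The model

Let $d\ge3$ and $\lambda>0$. With independent Brownian motions $B(x)$ and the lattice Laplacian $\Delta$, consider
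$$d\varphi_t(x)=\big[\Delta\varphi_t(x)-\lambda\varphi_t(x)^3-\nu\varphi_t(x)\big]dt+\sqrt2\,dB_t(x),\qquad x\in\mathbb Z^d. \tag{1}$$
Let $\nu_c$ be the infimum of those $\nu$ for which the associated Gibbs measure has finite susceptibility, and write $\nu=\nu_c+m$. For finite $\Lambda\subset\mathbb Z^d$ and $h\in\mathbb R^\Lambda$, the Gibbs measure is
$$\mu^\Lambda_{m,h}(d\varphi)\propto\exp\Big(-\tfrac12(\varphi,-\Delta\varphi)-\sum_{x\in\Lambda}\big[\tfrac\lambda4\varphi_x^4+\tfrac{\nu_c+m}2\varphi_x^2\big]+(h,\varphi)\Big)d\varphi ,$$
with $\varphi=0$ outside $\Lambda$. Other boundary values can be absorbed in $h$.

Let $\mu=\lim_{\Lambda\uparrow\mathbb Z^d}\mu^\Lambda_{0,0}$, and let $\varphi_t$ be the stationary solution of (1) with $\nu=\nu_c$ and law $\mu$. For $f\in\mathcal S(\mathbb R^d)$ put
$$f^\varepsilon(x)=\varepsilon^{(d+2)/2}f(\varepsilon x),\qquad \Phi^\varepsilon_t(f)=(f^\varepsilon,\varphi_{t/\varepsilon^2}).$$
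Then $\Phi^\varepsilon$ solves, on the lattice of mesh $\varepsilon$ and with discretized space-time white noise $\xi^\varepsilon$,
$$\partial_t\Phi^\varepsilon=\Delta_\varepsilon\Phi^\varepsilon-\lambda\varepsilon^{d-4}(\Phi^\varepsilon)^3-\nu_c\varepsilon^{-2}\Phi^\varepsilon+\sqrt2\,\xi^\varepsilon .$$
For $d=4$ this is the dynamical $\Phi^4_4$ equation with fixed coupling and the critical mass counterterm.

For $D>0$, $\Gamma\ge0$ and a space-time white noise $\zeta$, let $\Psi_t=\sqrt{2\Gamma}\int_{-\infty}^te^{(t-u)D\Delta}\zeta(du)$. This is the stationary solution on $\mathbb R^d$ of
$$\partial_t\Psi=D\Delta\Psi+\sqrt{2\Gamma}\,\zeta. \tag{2}$$

### 1.2 Results

Fourier integrals include the factor $(2\pi)^{-d}$. For $d\ge5$ set
$$\omega(p)=2\sum_i(1-\cos p_i),\qquad \mathsf B_d=\int_{[-\pi,\pi]^d}\omega^{-2}dp,\qquad \lambda_0(d)=\frac1{400(d+5)\mathsf B_d}.$$
Since $\mathsf B_d\sim(2d)^{-2}$, the threshold $\lambda_0(d)$ tends to infinity with $d$.

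**Theorem A (scaling limit).** *Let $d\ge5$ and $0<\lambda\le\lambda_0(d)$. There are constants $\Gamma\in(0,1)$ and $D\in[\Gamma,1]$ such that $\Phi^\varepsilon\to\Psi$ in law in $C([0,\infty);\mathcal S'(\mathbb R^d))$ as $\varepsilon\to0$.*

**Theorem B ($z=2$).** *Let $d\ge5$ and $0<\lambda\le\lambda_0(d)$. There is $C=C(d,\lambda)$ with the following property. For all $m\in[0,1]$, $L\ge1$, all $\Lambda$ of diameter at most $L$, all $h$ and all smooth $F$,*
$$\operatorname{Var}_{\mu^\Lambda_{m,h}}(F)\le C\min(m^{-1},L^2)\,\mu^\Lambda_{m,h}(|\nabla F|^2).$$
*Let $t_{\rm rel}(\nu)$ be the supremum over $\Lambda$ of the inverse spectral gap at $h=0$. Then*
$$(\nu-\nu_c)^{-1}\le t_{\rm rel}(\nu)\le C(\nu-\nu_c)^{-1}\qquad(\nu_c<\nu\le\nu_c+1).$$

**Theorem C (dynamical triviality).** *Let $d\ge3$ and let $\lambda>0$ be arbitrary. There are $\Gamma\in[0,1)$ and $D\in(0,1]$, with $\Gamma\le D$, such that:*

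1. *The family $(\Phi^\varepsilon)$ is tight in $C([0,\infty);\mathcal S')$ as $\varepsilon\to0$.*
2. *Every subsequential limit has the law of $(\Psi_t+Z)_{t\ge0}$, where the random distribution $Z$ is constant in time and independent of $\Psi$. In particular, $\Phi^\varepsilon_t-\Phi^\varepsilon_0\to\Psi_t-\Psi_0$ in law without passing to a subsequence.*
3. *If $d\ge4$, every subsequential limit is a Gaussian process.*

For $d=4$, and for $d\ge5$ with $\lambda>\lambda_0(d)$, we expect that $\Gamma>0$ and $Z=0$, but we do not prove this. In those cases Theorem C excludes an interacting limit but allows one that is frozen in time. The scaling limits concern stationary solutions with a lattice cutoff.

### 1.3 Previous results

Kupiainen [K] gave a Wilsonian renormalization group construction of the dynamical $\Phi^4_3$ equation, which was first solved by Hairer [H]. Duch [Du] developed this approach for the full subcritical range. These theories require $d<4$.

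Gaussian limits are known for some other critical or supercritical equations. Examples are KPZ in $d\ge3$ [MU], the Burgers equation [CGT], and the four-dimensional Anderson model [DS]. These have, respectively, a Cole–Hopf transform, an explicit Gaussian invariant measure, and linearity in the unknown. For uniformly convex gradient models, the analogue of Theorem A is in [GOS], following [NS]. Equation (1) has none of these features, and its potential at $\nu_c$ is a double well.

At a single time, Gaussianity is due to Aizenman [A] and Fröhlich [F] for $d\ge5$, and to Aizenman and Duminil-Copin [ADC] for $d=4$. The weakly coupled critical two-point function in $d\ge5$ was identified in [S, BHH]. These results do not determine the dynamics.

The value $z=2$ for $d>4$ is a classical prediction [HH]. The best previous bounds we know on $\mathbb Z^d$ are those of Bauerschmidt and Dagallier [BD1, BD2]. Their criterion turns a susceptibility bound $\chi\le a/m$ into $t_{\rm rel}\le Cm^{-(2a-1)}$, and gives a log-Sobolev inequality with the same constant. The exponent depends on the non-universal amplitude $a>1$. As noted in [BD2] for the Ising model, it is not the expected one. For the hierarchical model in $d=4$, the gap was found up to logarithmic factors in [BB].

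To our knowledge, Theorems A–C are new. Theorem B is a Poincaré inequality; we do not claim the corresponding log-Sobolev inequality.

### 1.4 Method

Like [BD1], we use the Polchinski flow, here in the form of stochastic localization [E], together with the Ding–Song–Sun inequality [DSS]. That inequality loses a constant factor at every scale.

To remove the loss, we observe that the fourth cumulant is a supermartingale along the linearized flow. This gives a one-sided bound on the fourth cumulant, and hence a two-sided bound on the third, *uniformly in the external field*. The covariance along the flow therefore concentrates around a conditional mean, which obeys the sharp bound. No separate large-field analysis is needed (Sections 3–4).

For the dynamics, we show that the Helffer–Sjöstrand operator has at most one stationary zero mode, and we homogenize around it. This is in the spirit of [KV, NS, GOS], but uses only nonnegativity of the operator in place of convexity (Sections 5–6).

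## 2. Equilibrium inputs

On $\mathbb Z^d$, $|x|$ is the sup norm. Constants $C,c$ may depend on $d$, $\lambda$ and fixed continuum test functions, but never on $\Lambda,h,m,\varepsilon$.

Let $G^\Lambda_m(x,y)=\mu^\Lambda_{m,0}(\varphi_x\varphi_y)$. By Griffiths' inequalities, this increases with $\Lambda$, and decreases with $\lambda$ and with the mass at each site. Let $G_m(x-y)$ be its limit as $\Lambda\uparrow\mathbb Z^d$, and let $\chi_m=\sum_xG_m(x)$. We use the following known results.

**(E1)** For every $h$, $\;0\le\operatorname{Cov}_{\mu^\Lambda_{m,h}}(\varphi_x,\varphi_y)\le G^\Lambda_m(x,y)$. This is the FKG inequality together with [DSS]; see [BD1, §2] for $\varphi^4$.

**(E2)** The infrared bounds ([FSS]; see [ADC, §5]) state that $0\le\hat G_m\le1/\omega$ for $m>0$, and that $G_0(x)\le C(1+|x|)^{2-d}$. Letting $m\downarrow0$ gives $\operatorname{Var}_\mu\big((f,\varphi)\big)\le\int|\hat f|^2\omega^{-1}dp$.

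**(E3)** At $h=0$, also with site-dependent masses, the fourth cumulant satisfies the Lebowitz and first skeleton inequalities [BFS]:
$$-6\lambda\sum_w\prod_{i=1}^4G^\Lambda(x_i,w)\le U_4(x_1,x_2,x_3,x_4)\le0 .$$

**(E4)** For $d\ge5$, $\;G_0(x)\ge c(1+|x|)^{2-d}$ [DCP].

**(E5)** For $d\ge4$, every subsequential limit of $\Phi^\varepsilon_0$ is a centred Gaussian field, possibly zero [A, F, ADC].

The sources for (E4) and (E5) vary the inverse temperature rather than $\nu$. Our point $m=0$ is critical in their sense, since $\chi_0=\infty$ while $G_0(x)\to0$. By (E2), our field is a bounded multiple of the normalized field in [ADC].

The measure $\mu$ is invariant under the lattice symmetries. It satisfies FKG and its covariance decays, so it is mixing under translations [N].

## 3. Bounds on the two-point function

In Sections 3 and 4 we assume $d\ge5$ and $\lambda\le\lambda_0(d)$. Set
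$$\eta=\frac1{128(d+5)},\qquad\alpha=1+\eta,\qquad m_*=1+|\nu_c|.$$
The choice of $\lambda_0$ gives $1-3\lambda\mathsf B_d\ge1/\alpha$.

**Lemma 1.** *For $m>0$ we have $1/m\le\chi_m\le\alpha/m$. For $0<m\le1$,*
$$G_m(x)\le Cm^{-1}\exp(-cm^{1/2+\eta}|x|).$$

*Proof.* Differentiation gives $-\partial_mG^\Lambda_m(x,y)=(G^\Lambda_m)^2(x,y)+\frac12\sum_zU_4(x,y,z,z)$, where the square is a matrix product. By (E2), $\sum_zG_m(z)^2\le\mathsf B_d$ for $m>0$. So (E3) gives, entrywise,
$$\alpha^{-1}(G^\Lambda_m)^2\le-\partial_mG^\Lambda_m\le(G^\Lambda_m)^2. \tag{3}$$
The upper bound holds for all real $m$.

Let $X_m=\sum_xG_m(x)\cosh(bx_1)$. This is the increasing limit of $X^\Lambda_m=\max_x\sum_yG_m^\Lambda(x,y)e^{b(y_1-x_1)}$. By (3), $0\le-\partial_mX^\Lambda_m\le(X^\Lambda_m)^2$ almost everywhere. Hence $1/X_m$ is $1$-Lipschitz in $m\in\mathbb R$. Taking $b=0$ and using $\chi_m=\infty$ for $m<0$, we get $\chi_m\ge1/m$.

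Integrate (3) and let $\Lambda\uparrow\mathbb Z^d$. For $0<r<s$,
$$\alpha^{-1}\int_r^sG_u*G_u\,du\le G_r-G_s\le\int_r^sG_u*G_u\,du. \tag{4}$$
Summing the left inequality gives $(1/\chi)'\ge1/\alpha$ almost everywhere. Thus $\chi_m\le\alpha/m$.

Now take $b=c_0m^{1/2+\eta}$ with $c_0$ small, and put $Y_r=X_r-\chi_r\ge0$. Since $G_{m_*}\le(1-\Delta)^{-1}$ pointwise, $Y_{m_*}\le Cb^2$. Sum the right inequality in (4) against $\cosh(bx_1)-1$:
$$Y_r\le Cb^2+\int_r^{m_*}(2\chi_u+Y_u)Y_u\,du .$$
Suppose that on an interval $I=[r_0,m_*]\subset[m,m_*]$ the function $X$ is finite and $\int_IY\le1$. Gronwall's inequality gives $Y_r\le Cb^2r^{-2\alpha}$ on $I$. Therefore $\int_IY\le Cb^2m^{-1-2\eta}\le\frac12$. By continuity of $1/X$, we may take $I=[m,m_*]$. Hence $X_m\le C/m$, and the decay bound follows by lattice symmetry. ∎

For $0<m\le s\le m_*$, let $K_{m,s}$ be the convolution exponential of $\int_m^sG_r\,dr$.

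**Lemma 2.** *For all $f$ and all $R\ge1$:*

(a) $\|K_{m,s}\|_1\le(s/m)^\alpha$;

(b) $\|K_{m,s}*f\|_4^4\le Cm^{-7/4-4\eta}\|f\|_2^4$;

(c) $\|K_{m,s}*f\|_2\le C(1+sR^2)^\alpha\big(\|f\|_2+R^{-d/2}\|f\|_1\big)$.

*Proof.* Part (a) follows from $\|K_{m,s}\|_1=\exp\int_m^s\chi_r\,dr$. Since $\hat G_r\le\min(\alpha/r,1/\omega)$,
$$0\le\hat K_{m,s}\le C\Big(1+\frac s{\max(m,\omega)}\Big)^\alpha .$$
In particular $\hat K_{m,s}^4\le Cm^{-7/4-4\eta}\omega^{-9/4}$, and $\omega^{-9/4}$ is integrable for $d\ge5$. The Hausdorff–Young and Hölder inequalities give $\|K_{m,s}*f\|_4\le\|\hat K_{m,s}\|_4\|f\|_2$, which proves (b).

For (c), split the Plancherel integral at $|p|=1/R$. Outside this ball, $\hat K_{m,s}\le C(1+sR^2)^\alpha$. Inside it, use $|\hat f|\le\|f\|_1$ and
$$\int_{|p|\le1/R}(1+s/\omega)^{2\alpha}dp\le CR^{-d}(1+sR^2)^{2\alpha},$$
which holds because $4\alpha<d$. ∎

## 4. The renormalization flow and Theorem B

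### 4.1 Cumulants

Fix $\Lambda$ and drop it from the notation. Let $\mathcal Z(m,h)$ be the partition function. Let $\kappa_n^{m,h}=\nabla_h^n\log\mathcal Z$ be the $n$-th cumulant, viewed as a symmetric multilinear form. Write $A$ for the covariance matrix $\kappa_2$.

We use the following elementary fact twice. For a $C^2$ function $k$ on $\mathbb R$,
$$0\le k\le a\ \text{ and }\ k''\ge-b\quad\Longrightarrow\quad|k'|^2\le2ab. \tag{5}$$
Indeed, $a\ge k(x+u)\ge uk'(x)-bu^2/2$ for every $u$.

Let $m\ge0$. By (E1), $\operatorname{Var}(\varphi_x)\le G_0(0)$ for every $h$. Integrating twice in $h_x$ shows that the centred spins are uniformly sub-Gaussian. So for each $n\ge2$, the entries of $\kappa_n$ are bounded uniformly in $\Lambda,m,h$.

Applying (5) to $A(x,y)$ as a function of $h_z$ gives
$$|\kappa_3^{m,h}(x,y,z)|\le CG_m(x-y)^{1/2}.$$
By symmetry, the same holds for any two of the three points. Put $R_m=m^{-1/2-2\eta}$. Lemma 1 then gives, for $0<m\le1$ and every $n$,
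$$\sum_{|y|>R_m}G_m(y)+\sum_{y,z:\ |y-x|\vee|z-x|>R_m}|\kappa_3^{m,h}(x,y,z)|\le C_nm^n,\qquad\sum_{y,z}|\kappa_3^{m,h}(x,y,z)|\le CR_m^{2d}. \tag{6}$$

### 4.2 The flow

Given $m\ge0$ and $h$, let $W$ be a Brownian motion in $\mathbb R^\Lambda$ and solve
$$dh_s=\nabla_h\log\mathcal Z(s,h_s)\,ds+dW_s\quad(s\ge m),\qquad h_m=h .$$
The drift is Lipschitz. Let $\mathcal F_s$ be the filtration of this process.

We use the standard description of stochastic localization [E, EM]. The process has the law of $h+(s-m)\varphi+\widetilde W_{s-m}$, where $\varphi\sim\mu_{m,h}$ and $\widetilde W$ is an independent Brownian motion. In this realization, $\mu_{s,h_s}$ is the conditional law of $\varphi$ given $\mathcal F_s$.

Write $A_s$ and $\kappa_n^s$ for the cumulants at $(s,h_s)$. The Jacobian $M_{r,s}=\partial h_s/\partial h_r$, which also underlies [MS], solves $\partial_sM_{r,s}=A_sM_{r,s}$ with $M_{r,r}=I$. Expanding this equation in a series and using (E1) gives, for $r>0$,
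$$0\le M_{r,s}(x,y)\le K_{r,s}(x-y). \tag{7}$$
For a vector $f$ we write $f_s=M_{m,s}f$.

The partition function satisfies $\partial_m\mathcal Z=-\frac12\Delta_h\mathcal Z$, so
$$\partial_m\log\mathcal Z+\tfrac12\Delta_h\log\mathcal Z+\tfrac12|\nabla_h\log\mathcal Z|^2=0.$$
Let $\mathcal D=\partial_m+\frac12\Delta_h+\nabla_h\log\mathcal Z\cdot\nabla_h$ be the generator of the flow. Differentiating three and four times in $h$ gives
$$\begin{aligned}\mathcal D\kappa_3(f,g,w)&=-\kappa_3(Af,g,w)-\kappa_3(f,Ag,w)-\kappa_3(f,g,Aw),\\ \mathcal D\kappa_4(f,f,f,f)&=-4\kappa_4(Af,f,f,f)-3\|\kappa_3(f,f,\cdot)\|_2^2 .\end{aligned}$$
By Itô's formula, up to martingale increments,
$$d\,\kappa_4^s(f_s,f_s,f_s,f_s)=-3\|\kappa^s_3(f_s,f_s,\cdot)\|_2^2\,ds, \tag{8}$$
$$d\,\kappa_3^s(\delta_x,g_s,w_s)=-\kappa_3^s(A_s\delta_x,g_s,w_s)\,ds. \tag{9}$$
The omitted terms are true martingales, since the cumulants are bounded.

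### 4.3 The third cumulant is small in every external field

The covariance has size $m^{-1}$, so the natural size of $\kappa_3$ is $m^{-3/2}$. We gain a power of $m$ over this.

**Lemma 3.** *For $0<m\le1$ and all $h$,*
$$|\kappa_3^{m,h}(f,g,w)|\le Cm^{-3/2+1/16}\|f\|_2\|g\|_2\|w\|_2 .$$

*Proof.* We first show that, for all $h$ and $f$,
$$\kappa_4^{m_*,h}(f,f,f,f)\ge-6\lambda\|f\|_4^4. \tag{10}$$
Take independent samples $\varphi,\varphi'$ from $\mu_{m_*,h}$, and set $p=(\varphi+\varphi')/\sqrt2$ and $q=(\varphi-\varphi')/\sqrt2$. We have $\varphi^4+\varphi'^4=\frac12(p^4+6p^2q^2+q^4)$. So, given $p$, the field $q$ is a $\varphi^4$ model in zero external field, with coupling $\lambda/2$ and masses $\nu_c+m_*+\frac32\lambda p_x^2\ge1$.

Its two-point function is at most $(1-\Delta)^{-1}$, a kernel of total mass one. By (E3), the conditional fourth cumulant of $(f,q)$ is at least $-3\lambda\|f\|_4^4$. The unconditional fourth cumulant is the mean of the conditional one plus $3\operatorname{Var}\big(\mathbb E[(f,q)^2\mid p]\big)\ge0$. It also equals $\frac12\kappa_4^{m_*,h}(f,f,f,f)$. This proves (10).

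By (8), the fourth cumulant is a supermartingale. Combining this with (10), (7) and Lemma 2(b),
$$\kappa_4^{m,h}(f,f,f,f)\ge-6\lambda\,\mathbb E\|f_{m_*}\|_4^4\ge-Cm^{-7/4-4\eta}\|f\|_2^4\qquad\text{for all }h .$$
Apply (5) to $k(u)=\kappa_2^{m,h+uf}(f,f)$, which lies between $0$ and $\chi_m\|f\|_2^2$. This gives $|\kappa_3^{m,h}(f,f,f)|\le Cm^{-11/8-2\eta}\|f\|_2^3$. Polarize, and use $2\eta\le1/16$. ∎

We also need a pointwise version. Let $N(m)$ be the supremum of $|\kappa_3^{m,h}(\delta_x,g,w)|$ over all $h$ and $x$, and all $g,w$ with $\|g\|_\infty\le1$ and $\|w\|_2\le1$. By (6), $N$ is locally bounded on $(0,1]$.

**Lemma 4.** *For $0<m\le1$, $\;N(m)\le Cm^{-3/2+1/64}$.*

*Proof.* By (9),
$$\kappa_3^{m,h}(\delta_x,g,w)=\mathbb E\,\kappa_3^1(\delta_x,g_1,w_1)+\int_m^1\mathbb E\,\kappa_3^s(A_s\delta_x,g_s,w_s)\,ds. \tag{11}$$
Let $Q=\{y:|y-x|\le2R_s\}$. Use (7), Lemma 2(a), and the dual form of Lemma 2(c) with $R=1$ and with $R=R_s$. Since $sR_s^2=s^{-4\eta}$, we obtain
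$$\|g_s\|_\infty\le(s/m)^\alpha,\qquad\|w_s\|_\infty\le C,\qquad\|1_Qw_s\|_2\le Cs^{-5\eta}.$$
By (6), the first term in (11) is at most $Cm^{-\alpha}$ in absolute value. Also by (6), in the integrand we may restrict $A_s\delta_x$ to $\{|y-x|\le R_s\}$, and then restrict $g_s$ and $w_s$ to $Q$. The total error is at most $C(s/m)^\alpha$.

Split what remains of $A_s\delta_x$ at distance $\rho=s^{-1/2+1/(16d)}$ from $x$. By (E1) and (E2), the inner part has $\ell^1$ norm at most $C\rho^2$, and the outer part has $\ell^2$ norm at most $C\rho^{(4-d)/2}$. Estimate the inner part using $N(s)$ and the outer part using Lemma 3. The integrand is then bounded in absolute value by
$$C(s/m)^\alpha\Big[1+\rho^2s^{-5\eta}N(s)+s^{-3/2+1/16}\rho^{(4-d)/2}R_s^{d/2}s^{-5\eta}\Big].$$
Here $\rho^2s^{-5\eta}=s^{-1+c_1}$ with $c_1=\frac1{8d}-5\eta>0$. The last term in the bracket is $s$ raised to the power
$$-\tfrac52+\tfrac1{16}-\tfrac{d-4}{32d}-(d+5)\eta\ \ge\ -\tfrac52+\tfrac1{64}.$$
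Thus $n(m)=m^\alpha N(m)$ satisfies
$$n(m)\le Cm^{\alpha-3/2+1/64}+C\int_m^1s^{-1+c_1}n(s)\,ds .$$
The first term decreases in $m$, and the kernel is integrable on $(0,1)$. Gronwall's inequality finishes the proof. ∎

### 4.4 Sharp growth of the linearized flow

**Lemma 5.** *Let $0<m\le r<s\le1$ and $\bar A=\mathbb E[A_s\mid\mathcal F_r]$. Then $0\le\bar A\le(s-r)^{-1}$ as quadratic forms. For every $\mathcal F_r$-measurable vector $g$,*
$$\mathbb E\big[\|(A_s-\bar A)g\|_2^2\mid\mathcal F_r\big]^{1/2}\le Cs^{-1+1/128}(s/r)^{\alpha/2}\|g\|_2 .$$

*Proof.* The $\mathcal F_s$-measurable vector $(h_s-h_r)/(s-r)$ differs from $\varphi$ by a Gaussian vector of covariance $(s-r)^{-1}I$, independent of $\mathcal F_r$. Conditional variance is the least mean square error, so the first claim follows.

For the second claim, condition on $\mathcal F_r$. By Lemma 4, the function $h_s\mapsto(A_sg)(x)$ has gradient of Euclidean norm at most $N(s)\|g\|_\infty$. The Malliavin derivative of $h_s$ at time $u\in[r,s]$ is $M_{u,s}$, whose norm is at most $(s/r)^\alpha$. The Gaussian Poincaré inequality gives
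$$\sup_x\big\|((A_s-\bar A)g)(x)\big\|_{L^2}\le s^{1/2}(s/r)^\alpha N(s)\|g\|_\infty\le Cs^{-1+1/64}(s/r)^\alpha\|g\|_\infty .$$
On the other hand, (E1) gives $|A_s-\bar A|\le G_s$ entrywise, so
$$\sum_x\big\|((A_s-\bar A)g)(x)\big\|_{L^2}\le\alpha s^{-1}\|g\|_1 .$$
Apply the Riesz–Thorin theorem between these bounds $\ell^\infty\to\ell^\infty(L^2)$ and $\ell^1\to\ell^1(L^2)$. ∎

**Proposition 6.** *For $0<m\le m_*$, every initial field $h$ and every $f$,*
$$\mathbb E\|M_{m,m_*}f\|_2^2\le Cm^{-2}\|f\|_2^2 .$$

The deterministic bound (7) gives only $m^{-2\alpha}$.

*Proof.* By (7), it suffices to take $m\le1$ and to estimate $f_1=M_{m,1}f$. For $s\in[m,1]$ put
$$r(s)=\max\big(m,\tfrac12s^{1+1/128}\big),\qquad\bar A_s=\mathbb E[A_s\mid\mathcal F_{r(s)}].$$
Solve $\partial_s\bar f_s=\bar A_s\bar f_s$ with $\bar f_m=f$. Since $r$ is nondecreasing, $\bar f_s$ is $\mathcal F_{r(s)}$-measurable.

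For $s\le2m$ we have $\|\bar A_s\|\le\alpha/s$. For $s\ge2m$ we have $r(s)\le s/2$, and Lemma 5 gives
$$\|\bar A_s\|\le\frac1{s-r(s)}\le\frac1s+\frac{2m}{s^2}+s^{-1+1/128}.$$
Therefore $\|\bar f_s\|_2\le C(s/m)\|f\|_2$.

Since $s/r(s)\le2s^{-1/128}$, Lemma 5 also gives
$$\big(\mathbb E\|(A_s-\bar A_s)\bar f_s\|_2^2\big)^{1/2}\le Cs^{-1+1/300}\,\frac sm\,\|f\|_2 .$$
Now use Duhamel's formula $f_1-\bar f_1=\int_m^1M_{s,1}(A_s-\bar A_s)\bar f_s\,ds$ and the bound $\|M_{s,1}\|\le s^{-\alpha}$:
$$\big(\mathbb E\|f_1-\bar f_1\|_2^2\big)^{1/2}\le\frac Cm\|f\|_2\int_0^1s^{-1-\eta+1/300}\,ds .$$
The integral is finite because $\eta\le1/1280$. ∎

### 4.5 Proof of Theorem B

By approximation, we may assume that $F$ and $\nabla F$ are bounded. The function $\mathcal Z(m,h)\mu_{m,h}(F)$ solves the same backward heat equation as $\mathcal Z$. Hence $\mathcal D\mu_{m,h}(F)=0$, and
$$v=\nabla_h\mu_{m,h}(F)=\operatorname{Cov}_{\mu_{m,h}}(F,\varphi)$$
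satisfies $\mathcal Dv=-Av$. Write $v_s$ for its value at $(s,h_s)$. Then $d\mu_{s,h_s}(F)=v_s\cdot dW_s$, and $(v_s,f_s)$ is a martingale.

At $s=m_*$, the Hessian of the energy is at least $I$. The Brascamp–Lieb inequality therefore bounds both $\operatorname{Var}_{\mu_{m_*,h_{m_*}}}(F)$ and $\|v_{m_*}\|_2^2$ by $\mu_{m_*,h_{m_*}}(|\nabla F|^2)$. By the martingale property and Cauchy–Schwarz, for $0\le m\le m_*$,
$$\operatorname{Cov}_{\mu_{m,h}}\big(F,(f,\varphi)\big)^2\le\mathbb E\|M_{m,m_*}f\|_2^2\ \mu_{m,h}(|\nabla F|^2). \tag{12}$$

By (E1) and (E2), $\|A_s\|\le CL^2$ for all $s\ge0$. So $\|M_{m,L^{-2}}\|\le C$ when $m\le L^{-2}$. Combine this with the Markov property and Proposition 6, and apply (12) at the point $(s,h_s)$:
$$\|v_s\|_2^2\le C\min(s^{-1},L^2)^2\,\mu_{s,h_s}(|\nabla F|^2).$$
It follows that
$$\operatorname{Var}_{\mu_{m,h}}(F)=\int_m^{m_*}\mathbb E\|v_s\|_2^2\,ds+\mathbb E\operatorname{Var}_{\mu_{m_*,h_{m_*}}}(F)\le C\min(m^{-1},L^2)\,\mu_{m,h}(|\nabla F|^2).$$
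Finally, testing with $F=\sum_{x\in\Lambda}\varphi_x$ on large cubes gives $t_{\rm rel}\ge\chi_m\ge1/m$. ∎

The following consequence is needed for Theorem A.

**Corollary 7.** *Let $\varphi^\Lambda_t$ be the stationary solution of (1) in $\Lambda$, with $\nu=\nu_c$ and zero boundary values. For $0<\varepsilon\le1$ and $t>0$,*
$$\mathbb E\big[(f,\varphi^\Lambda_t)(f,\varphi^\Lambda_0)\big]\le\frac C{\varepsilon^4t}\big(\|f\|_2^2+\varepsilon^d\|f\|_1^2\big).$$

*Proof.* Start the flow at $(0,0)$. Apply (7) and Lemma 2(c) to $M_{r,\varepsilon^2}$ with $R=1/\varepsilon$, and let $r\downarrow0$. This gives $\|M_{0,\varepsilon^2}f\|_2^2\le C(\|f\|_2^2+\varepsilon^d\|f\|_1^2)$. Applying Proposition 6 from time $\varepsilon^2$ onwards,
$$\mathbb E\|M_{0,m_*}f\|_2^2\le C\varepsilon^{-4}\big(\|f\|_2^2+\varepsilon^d\|f\|_1^2\big).$$
In (12) take $F(\varphi)=\mathbb E[(f,\varphi^\Lambda_t)\mid\varphi_0^\Lambda=\varphi]$. Since $ae^{-2ta}\le t^{-1}e^{-ta}$ for $a\ge0$, the spectral theorem gives $\mu_{0,0}(|\nabla F|^2)\le t^{-1}\operatorname{Cov}(F,(f,\varphi))$. The claim follows. ∎

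## 5. The linearized dynamics

In this section $d\ge3$, $\lambda>0$ is arbitrary, and $\nu=\nu_c$.

### 5.1 Preliminaries

We recall the standard construction of the infinite system (see [DR]). The drift in (1) is one-sided Lipschitz in $\ell^2$ with weight $e^{-|x|}$, which gives pathwise uniqueness in that space. Drive the stationary solutions $\varphi^\Lambda$ in growing cubes by the same noise, and couple their initial data so that they converge. The one-sided bound then gives $\varphi^\Lambda_t(x)\to\varphi_t(x)$ in $L^2$, locally uniformly in $t$.

The limit is a reversible Markov process, covariant under the lattice symmetries. We extend it to $t\in\mathbb R$ and let $\mathcal G_t$ be its filtration. Corollary 7 passes to this limit when its hypotheses hold.

Write (1) for the process on $[0,t]$ and for its time reversal, and subtract. The drift integrals cancel. Thus, for $f\in\ell^1$, the variable $2(f,\varphi_t-\varphi_0)$ is a difference of two centred Gaussian variables of variance $2t\|f\|_2^2$. (This is the Lyons–Zheng decomposition.) Hence
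$$\mathbb E(f,\varphi_t-\varphi_0)^2\le2t\|f\|_2^2,\qquad\mathbb E(f,\varphi_t-\varphi_0)^4\le12t^2\|f\|_2^4. \tag{13}$$
By the first bound, the spectral measure $\varrho$ of $(f,\varphi)$ satisfies $\int a\,d\varrho(a)\le\|f\|_2^2$. So for $t\ge0$ and $T>0$,
$$\big\|\mathbb E[(f,\varphi_t-\varphi_0)\mid\mathcal G_{-T}]\big\|_{L^2}^2=\int e^{-2Ta}(1-e^{-ta})^2d\varrho(a)\le\frac{t^2}T\|f\|_2^2. \tag{14}$$

### 5.2 A martingale representation

Let $X$ be a random walk with generator $\Delta$, independent of $\varphi$. Set
$$\mathcal W_t=\exp\Big(-\int_0^t\big[3\lambda\varphi_u(X_u)^2+\nu_c\big]du\Big),\qquad\mathcal T_tf(x,\varphi)=\mathbb E_{x,\varphi}[\mathcal W_tf(X_t)].$$
For $f\in\ell^1$ and $s<t$,
$$(f,\varphi_t)=\mathbb E[(f,\varphi_t)\mid\mathcal G_s]+\sqrt2\sum_x\int_s^t\mathcal T_{t-u}f(x,\varphi_u)\,dB_u(x). \tag{15}$$

To see this, work first in finite volume and solve the linearized equation by the Feynman–Kac formula. The Malliavin derivative of $(f,\varphi^\Lambda_t)$ at $(u,x)$ equals
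$$\sqrt2\,\mathbb E^X_x\Big[e^{-\int_u^t[3\lambda\varphi^\Lambda_v(X_{v-u})^2+\nu_c]dv}f(X_{t-u});\ X_{[0,t-u]}\subset\Lambda\Big].$$
This is bounded by $\sqrt2\,e^{|\nu_c|(t-u)}(e^{(t-u)\Delta}|f|)(x)$. By dominated convergence and closedness of the derivative, the formula passes to $\mathbb Z^d$. The Clark–Ocone formula and the Markov property then give (15).

Let $\mathcal H=L^2(\mu;\mathbb C)$. Define shifts by $(\tau_x\varphi)(y)=\varphi(x+y)$ and $S_xu=u\circ\tau_x$. By reversibility and path continuity,
$$u\mapsto\mathbb E_\varphi\big[e^{-\int_0^t[3\lambda\varphi_v(0)^2+\nu_c+2d]dv}u(\varphi_t)\big]$$
is a strongly continuous, self-adjoint, positivity preserving semigroup $e^{-t\widetilde H}$ on $\mathcal H$. For $k\in\mathbb R^d$, define the self-adjoint operator
$$H_k=\widetilde H-\sum_{y\sim0}e^{ik\cdot y}S_y,$$
where the sum is over the $2d$ neighbours of the origin. Expanding in the number of jumps of $X$ gives
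$$e^{-tH_k}u(\varphi)=\mathbb E_{0,\varphi}\big[\mathcal W_t\,e^{ik\cdot X_t}u(\tau_{X_t}\varphi_t)\big]. \tag{16}$$
In particular,
$$\mathcal T_tf(x,\varphi)=\int_{[-\pi,\pi]^d}\hat f(k)e^{ik\cdot x}(e^{-tH_k}1)(\tau_x\varphi)\,dk. \tag{17}$$

### 5.3 The zero mode

**Lemma 8.** *We have $H_k\ge0$ for all $k$. The kernel of $H_0$ is either trivial or spanned by a strictly positive function, and it does not contain $1$.*

*Proof.* Apply the Itô isometry to (15) with $f=\delta_0$, and use (17) and Parseval's identity:
$$2\int_0^\infty\!\!\int_{[-\pi,\pi]^d}\|e^{-tH_k}1\|^2\,dk\,dt\le G_0(0).$$
Let $u$ be bounded. By (16), each Fourier coefficient of $k\mapsto e^{-tH_k}u$ is pointwise at most $\|u\|_\infty$ times the corresponding coefficient for $u=1$. So the same double integral is finite for $u$.

Thus, for almost every $k$, we have $\int_0^\infty\|e^{-tH_k}u\|^2dt<\infty$ for all $u$ in a countable dense set. This forces $H_k\ge0$. Since $k\mapsto H_k-H_0$ is norm continuous, $H_k\ge0$ for every $k$.

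The operator $H_0$ is real. Let $u\in\ker H_0$ be real. Then $|u|\le e^{-tH_0}|u|$, and equality holds because the semigroup is a contraction. So the positive and negative parts of $u$ lie in the kernel.

If $0\le u\in\ker H_0$, then
$$u=e^{-t\widetilde H}u+\int_0^te^{-s\widetilde H}\sum_{y\sim0}S_yu\,ds ,$$
and all terms are nonnegative. Pair with $1_{\{u=0\}}$, divide by $t$, and let $t\downarrow0$. This shows that $S_yu=0$ on $\{u=0\}$. So $\{u=0\}$ is translation invariant, and it has measure $0$ or $1$ by ergodicity.

Every nonzero real element of the kernel therefore has a strict sign. Two such functions cannot be orthogonal, so the kernel has dimension at most one.

Finally, (16) gives $t^{-1}(1-e^{-tH_0}1)\to3\lambda\varphi(0)^2+\nu_c$ in $L^1(\mu)$, and this limit is not zero. ∎

Let $\theta$ be the orthogonal projection of $1$ onto $\ker H_0$, and define
$$\Gamma=\mu(\theta^2)=\mu(\theta).$$
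By Lemma 8, $0\le\Gamma<1$.

**Lemma 9.** *There is $D\in[0,1]$ such that, for all $k\in\mathbb R^d$ and $t>0$,*
$$e^{-t\varepsilon^{-2}H_{\varepsilon k}}1\to e^{-tD|k|^2}\theta\quad\text{in }\mathcal H .$$

*Proof.* Fix $k$. Then $H_{\varepsilon k}=H_0+\varepsilon J_1+\varepsilon^2J_2+O(\varepsilon^3)$, with error in operator norm, where
$$J_1=-i\sum_{y\sim0}(k\cdot y)S_y,\qquad J_2=\tfrac12\sum_{y\sim0}(k\cdot y)^2S_y$$
are bounded and self-adjoint. Since $0\le H_{2\varepsilon k}=2H_{\varepsilon k}-H_0+O(\varepsilon^2)$, we have $H_0\le2H_{\varepsilon k}+C_k\varepsilon^2$.

Fix $z>0$ and put $u_\varepsilon=(z+\varepsilon^{-2}H_{\varepsilon k})^{-1}1$. The last inequality gives
$$\|u_\varepsilon\|\le1/z,\qquad\|H_0^{1/2}u_\varepsilon\|\le C_{k,z}\,\varepsilon. \tag{18}$$
So every weak limit point of $u_\varepsilon$ lies in $\ker H_0$. We claim that
$$u_\varepsilon\rightharpoonup(z+D|k|^2)^{-1}\theta. \tag{19}$$
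If the kernel is trivial, this is immediate, and we set $D=1$.

Otherwise, let $\vartheta$ be the positive unit vector in the kernel. For $v\in\operatorname{Dom}H_0$ and real $\varepsilon$ of either sign,
$$0\le\langle\vartheta+\varepsilon v,H_{\varepsilon k}(\vartheta+\varepsilon v)\rangle=\varepsilon\langle\vartheta,J_1\vartheta\rangle+\varepsilon^2\big[\langle v,H_0v\rangle+2\operatorname{Re}\langle J_1\vartheta,v\rangle+\langle\vartheta,J_2\vartheta\rangle\big]+O(|\varepsilon|^3).$$
Hence the first-order term vanishes and the bracket is nonnegative. Optimizing over complex multiples of $v$ gives
$$|\langle J_1\vartheta,v\rangle|^2\le\langle\vartheta,J_2\vartheta\rangle\,\|H_0^{1/2}v\|^2 .$$
By the Riesz theorem, there is a unique $j$ in the closure of $H_0^{1/2}\operatorname{Dom}H_0$ such that $\langle J_1\vartheta,v\rangle=\langle j,H_0^{1/2}v\rangle$ for all $v\in\operatorname{Dom}H_0$. Moreover,
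$$q(k):=\langle\vartheta,J_2\vartheta\rangle-\|j\|^2\in[0,|k|^2].$$
The vector $j$ is linear in $k$, so $q$ is a quadratic form. The lattice symmetries fix $\vartheta$, so $q$ is invariant under permutations and reflections of the coordinates. Thus $q(k)=D|k|^2$ for some $D\in[0,1]$.

Pair the equation for $u_\varepsilon$ with $\vartheta+\varepsilon v$:
$$\langle\vartheta,1\rangle=\langle z\vartheta+J_2\vartheta+J_1v,u_\varepsilon\rangle+\varepsilon^{-1}\langle H_0^{1/2}v+j,H_0^{1/2}u_\varepsilon\rangle+O(\varepsilon).$$
If $u_\varepsilon\rightharpoonup a\vartheta$ along a subsequence, then (18) gives
$$\Big|\langle\vartheta,1\rangle-a\big(z+\langle\vartheta,J_2\vartheta\rangle+\langle H_0^{1/2}v,j\rangle\big)\Big|\le C_{k,z}\|H_0^{1/2}v+j\|.$$
Letting $H_0^{1/2}v\to-j$ yields $a=\langle\vartheta,1\rangle/(z+q(k))$. This proves (19).

The functions $(z+\cdot)^{-1}$, $z>0$, span a dense subspace of $C_0([0,\infty))$. So (19) gives the convergence in the lemma weakly, for every $t>0$. Using this at time $2t$ and pairing with $1$ gives convergence of the norms. The convergence is therefore strong. ∎

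## 6. The scaling limit

### Proof of Theorem C

*Tightness.* For $f\in\mathcal S$ we have $\|f^\varepsilon\|_2^2\le C\varepsilon^2$, and $\operatorname{Var}\Phi_0^\varepsilon(f)\le C$ by (E2). By (13) and Kolmogorov's criterion, each process $\Phi^\varepsilon_\cdot(f)$ is tight. Mitoma's theorem [M] gives part 1.

*The martingale part.* Let $\mathcal S_0$ be the dense subspace of real Schwartz functions with compactly supported Fourier transform. Write $p_t=e^{tD\Delta}$ on $\mathbb R^d$. For $f\in\mathcal S_0$ and small $\varepsilon$, Poisson summation gives $\widehat{f^\varepsilon}(\varepsilon k)=\varepsilon^{(2-d)/2}\hat f(k)$ whenever $\varepsilon k\in[-\pi,\pi]^d$. By (17) and Parseval's identity,
$$\varepsilon^{-2}\sum_x\big\|\mathcal T_{t/\varepsilon^2}f^\varepsilon(x,\cdot)-(p_tf)^\varepsilon(x)\,\theta\circ\tau_x\big\|^2=\int|\hat f(k)|^2\big\|e^{-t\varepsilon^{-2}H_{\varepsilon k}}1-e^{-tD|k|^2}\theta\big\|^2dk. \tag{20}$$
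By Lemmas 8 and 9, this is uniformly bounded and tends to zero for each $t>0$.

Fix $f_1,\dots,f_n\in\mathcal S_0$, times $t_1,\dots,t_n\ge0$, and $T>0$. Put
$$S^\varepsilon=\sum_j\Phi^\varepsilon_{t_j}(f_j),\qquad g_u=\sum_j1_{\{u<t_j\}}\,p_{t_j-u}f_j,\qquad\mathcal G=\mathcal G_{-T/\varepsilon^2}.$$
By (15), (20) and dominated convergence,
$$S^\varepsilon-\mathbb E[S^\varepsilon\mid\mathcal G]=\sqrt2\sum_x\int_{-T/\varepsilon^2}^\infty(g_{\varepsilon^2u})^\varepsilon(x)\,\theta(\tau_x\varphi_u)\,dB_u(x)+o_{L^2}(1).$$
The stochastic integral has total quadratic variation
$$2\int_{-T}^\infty\varepsilon^d\sum_xg_u(\varepsilon x)^2\,\theta(\tau_x\varphi_{u/\varepsilon^2})^2\,du .$$
By stationarity and the spatial mean ergodic theorem for $\theta^2\in L^1(\mu)$, this converges in $L^1$ to the constant
$$\sigma_T^2=2\Gamma\int_{-T}^\infty\|g_u\|_{L^2}^2\,du .$$
Represent the integral as a time-changed Brownian motion independent of $\mathcal G$. We obtain
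$$\mathbb Ee^{iS^\varepsilon}=e^{-\sigma_T^2/2}\,\mathbb Ee^{i\mathbb E[S^\varepsilon\mid\mathcal G]}+o(1),\qquad\operatorname{Var}S^\varepsilon=\sigma_T^2+\operatorname{Var}\mathbb E[S^\varepsilon\mid\mathcal G]+o(1). \tag{21}$$

Take $S^\varepsilon=\Phi_0^\varepsilon(f)$ in the second identity, use (E2), and let $T\to\infty$:
$$2\Gamma\int_0^\infty\!\!\int|\hat f(k)|^2e^{-2uD|k|^2}dk\,du\le\int|\hat f(k)|^2|k|^{-2}dk .$$
If $\Gamma>0$, this forces $D\ge\Gamma$. If $\Gamma=0$, then $\ker H_0$ is trivial and we chose $D=1$. In both cases $\Psi$ is well defined, and as $T\to\infty$,
$$\sigma_T^2\uparrow\sigma^2:=\operatorname{Var}\sum_j\Psi_{t_j}(f_j).$$

*The remote past.* Let $F=\sum_jf_j$. By (14),
$$\big\|\mathbb E[S^\varepsilon-\Phi^\varepsilon_0(F)\mid\mathcal G]\big\|_{L^2}\le CT^{-1/2},$$
where $C$ depends on the $t_j$ and $f_j$ but not on $\varepsilon$ or $T$. Apply (21) to both $S^\varepsilon$ and $\Phi^\varepsilon_0(F)$. Let $\varepsilon\to0$ along a subsequence on which $\Phi^\varepsilon\to\Phi$ in law, and then let $T\to\infty$. The result is
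$$\mathbb E\exp\Big(i\sum_j\Phi_{t_j}(f_j)\Big)=e^{-\sigma^2/2}\,\mathcal C(F), \tag{22}$$
where
$$\mathcal C(F)=e^{\frac12\operatorname{Var}\Psi_0(F)}\,\mathbb Ee^{i\Phi_0(F)}=\lim_{T\to\infty}\lim_\varepsilon\mathbb Ee^{i\mathbb E[\Phi^\varepsilon_0(F)\mid\mathcal G]}. \tag{23}$$
The first expression in (23) is continuous on $\mathcal S$. The second shows that $\mathcal C$ is positive definite on $\mathcal S_0$, and hence on $\mathcal S$. By the Minlos theorem, $\mathcal C$ is the characteristic functional of a random distribution $Z$. Identity (22) is then part 2.

If $d\ge4$, then $\Phi_0$ is Gaussian by (E5). By (23), $Z$ is Gaussian as well. This proves part 3. ∎

### Proof of Theorem A

Let $d\ge5$ and $\lambda\le\lambda_0(d)$. For $f\in\mathcal S_0$ we have $\|f^\varepsilon\|_2^2+\varepsilon^d\|f^\varepsilon\|_1^2\le C\varepsilon^2$. By reversibility and Corollary 7,
$$\operatorname{Var}\mathbb E\big[\Phi^\varepsilon_0(f)\mid\mathcal G_{-T/\varepsilon^2}\big]=\mathbb E\big[\Phi^\varepsilon_{2T}(f)\Phi^\varepsilon_0(f)\big]\le C/T, \tag{24}$$
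uniformly in $\varepsilon$. So $\mathcal C\equiv1$ in (23). Thus $Z=0$ for every subsequential limit, and $\Phi^\varepsilon\to\Psi$.

It remains to show that $\Gamma>0$. Choose a nonzero $f\ge0$ in $\mathcal S_0$. By (E4), (21) and (24), for every $T>0$,
$$0<c\le\liminf_{\varepsilon\to0}\operatorname{Var}\Phi^\varepsilon_0(f)\le2\Gamma T\|f\|_{L^2}^2+C/T .$$
Taking $T$ large gives $\Gamma>0$. ∎
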